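# CAT(0) groups that are not automatic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a group acting properly, cocompactly and diagonally on the product of a Euclidean space and a locally finite tree is asynchronously automatic only if it is virtually the direct product of a free abelian group and a free group. Applied to a group of Leary and Minasyan, this gives a CAT(0) group that is not automatic, and shows that automaticity is not a quasi-isometry invariant. We also determine which generalised Baumslag–Solitar groups, of any rank, are automatic.

## 1. Introduction

### The problem and previous results

Is every CAT(0) group automatic? The question goes back to the early theory of automatic groups; see [FHT, §6.6], [Re, §6] and the history in [LM, §1]. Niblo and Reeves [NR] gave a positive answer for groups acting geometrically on CAT(0) cube complexes.

The strongest negative results concern the more restrictive property of biautomaticity. Leary and Minasyan [LM] proved that
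$$G_P=\langle a,b,t\mid [a,b]=1,\ ta^2b^{-1}t^{-1}=a^2b,\ tab^2t^{-1}=a^{-1}b^2\rangle$$
is CAT(0) and not biautomatic. Shepherd and Valiunas [SV] determined which graphs of groups with all vertex and edge groups $\mathbb Z^n$ have CAT(0) or biautomatic fundamental group. Hughes and Valiunas found a non-biautomatic lattice in the product of the hyperbolic plane and a tree [HV1], and showed that it is asynchronously automatic [HV2].

These obstructions use the quasiconvexity of centralisers in biautomatic structures. That property can fail for automatic structures, and automaticity of the examples was left open [Re, §6], [HV1]. Hughes and Valiunas also asked whether every CAT(0) group is at least asynchronously automatic [HV2, Question 1.4(c)], and suggested the Leary–Minasyan groups as candidate counterexamples. Bridson [Br] constructed combable groups that are not automatic, but his obstruction is a cubic Dehn function, which a CAT(0) group cannot have.

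### New results

**Theorem A.** *Let $G$ act by isometries on $E=\mathbb R^n$ and by automorphisms on a locally finite tree $T$, so that the diagonal action on $E\times T$ is proper and cocompact. Let $\rho\colon G\to O(n)$ be the linear part of the action on $E$. The following are equivalent.*

1. *$G$ is automatic.*
2. *$G$ is asynchronously automatic.*
3. *$\rho(G)$ is finite.*
4. *$G$ is virtually $\mathbb Z^n\times F$ with $F$ free of finite rank.*

The group $G_P$ acts in this way on $\mathbb R^2\times T_{10}$, where $T_{10}$ is the 10-regular tree, and $\rho(t)$ is a rotation of infinite order [LM, §1]. The automatic group $\mathbb Z^2\times F_5$ acts geometrically on the same space. This gives the following.

**Corollary B.** *The CAT(0) group $G_P$ is neither automatic nor asynchronously automatic. Neither property is invariant under quasi-isometry, even among CAT(0) groups.*

**Theorem C.** *Let $G$ be the fundamental group of a finite graph of groups in which all vertex and edge groups are $\mathbb Z^n$. Then $G$ is automatic if and only if its modular homomorphism $G\to GL_n(\mathbb Q)$ has finite image, and hence if and only if $G$ is biautomatic.*

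### The method

Our counting of cosets resembles that of Elder and Willis [EW] for Baumslag–Solitar groups. They study the group through the finite orbits of a commensurated subgroup $H$ on $G/H$. The growth of these orbits along the powers of an element gives its scale, and comparing an element with its inverse gives the modular function.

We use the same orbits to build the sets $S_D=(H\gamma H)^D$, where $\rho(\gamma)$ has an eigenvalue $\zeta$ that is not a root of unity. The set $S_D$ consists of $\sigma^D$ cosets of $H$. For $G_P$ and $\gamma=t$, the number $\sigma=5$ is the scale of $t$ in the totally disconnected completion. The modular function is trivial here, which lets us compare averages over different cosets.

Suppose $G$ has asynchronously automatic normal forms. We cut the normal form of $g\in S_D$ where it finally passes level $j$ of the tree. In the directions rotated by $\zeta$, the part after the cut moves little on average (§4). So replacing $g$ by $gh$, for a fixed $h\in H$, moves the cut point by about $\zeta^D$ on average. But these averages satisfy a linear recurrence in $D$ given by a nonnegative matrix of bounded size (§5). This contradicts the Perron–Frobenius theorem.

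The use of finitely many flat directions in §4 is related to the finite-boundary argument of [LM]. The last step is the mechanism behind Berstel's theorem on the poles of nonnegative rational series.

## 2. Setting

In §§2–5, $G$ is as in Theorem A. We assume, for a contradiction, that $G$ is asynchronously automatic and $\rho(G)$ is infinite. The letter $C$ denotes positive constants that depend only on the objects fixed in this section. Any further dependence is indicated.

### Automata

A *two-tape automaton* is a finite directed graph with initial and final states. Each edge is labelled by a pair whose entries are letters or the empty word. A *run* is a path from an initial state to a final state.

We use the following standard facts. There are a finite generating alphabet $A$ and a regular language $L\subset A^*$ containing exactly one word $w_g$ for each $g\in G$, such that each relation $\{(w_g,w_{ga}):g\in G\}$, $a\in A$, is accepted by a two-tape automaton. See [E+, Theorem 2.5.1] for automatic groups, and [E+, §7.3] or [NS] for asynchronously automatic groups.

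These relations are graphs of rational functions. Rational functions are closed under composition and are realised by unambiguous automata [Be, Chapters III and IV]. Hence:

> For each $h\in G$ there is a two-tape automaton $\mathcal M_h$ with exactly one run labelled $(w_g,w_{gh})$ for each $g\in G$, and no other runs.

Fix a deterministic automaton $\mathcal W$ accepting $L$. In every automaton we delete the states that lie on no run. For a word or a path $p$ in $\mathcal W$, write $|p|$ for its length and $\bar p$ for its value in $G$. Since normal forms are unique, distinct paths in $\mathcal W$ with the same endpoints have distinct values.

Let $d$ be the word metric and $|g|=d(1,g)$. Two paths in the Cayley graph *$K$-fellow travel* if they can be traversed monotonically from start to finish, with pauses allowed, while staying within distance $K$.

If a path in $\mathcal M_h$ from an initial state to $q$ has label $(u,u')$, then $\bar u^{-1}\bar u'$ depends only on $q$. To see this, append a fixed path from $q$ to a final state. So the two tapes stay a bounded distance apart. Applying this to generators gives:
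$$w_g\text{ and }w_{g'}\text{ fellow travel with constant } C\,d(g,g'). \tag{2.1}$$

### Geometry

Put $x(g)=g\cdot0\in E$, so that $x(gg')=x(g)+\rho(g)x(g')$.

The stabiliser of any point of $T$ acts properly and cocompactly on $E$. By Bieberbach's theorem it has finite image under $\rho$, and its intersection with $\ker\rho$ acts with finite kernel as a lattice of translations.

By Schur's theorem, a finitely generated linear torsion group is finite. So there is $\gamma\in G$ such that $R=\rho(\gamma)$ has infinite order. Then $\gamma$ fixes no point of $T$, so it translates along an axis by some $\ell>0$.

Choose a point $o$ on this axis that is neither a vertex nor the midpoint of an edge. Its stabiliser fixes the edge containing it. Let $T_+$ be the component of $T\setminus\{o\}$ containing $\gamma o$. Put
$$|g|_T=d_T(o,go),\qquad \kappa=\max_{a\in A}|\bar a|_T,\qquad H=\{g: go=o,\ \rho(g)=1\}.$$
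The subgroup $H$ has finite index in the stabiliser of $o$, and it is commensurated because $T$ is locally finite. Each set $\{g:|g|_T\le r\}$ is a finite union of cosets $gH$, so $\rho$ takes finitely many values on it. Moreover,
$$\#\{g:|g|_T\le r,\ |x(g)|\le s\}\le C^{r+1}(1+s)^n. \tag{2.2}$$
By the Švarc–Milnor lemma, $1+|g|$ is comparable to $1+|x(g)|+|g|_T$.

The orthogonal matrix $R$ has an eigenvalue $\zeta$ that is not a root of unity. Choose a nonzero real-linear map $\varphi\colon E\to\mathbb C$ with $\varphi\circ R=\zeta\varphi$. After rescaling $\varphi$, fix $h\in H$ with
$$\varphi(x(h))=1.$$

### The tree of cosets

For a coset $\alpha=gH$, the objects $o_\alpha=go$, $T_\alpha=gT_+$ and $\rho(\alpha)=\rho(g)$ are well defined. The pair $(o_\alpha,\rho(\alpha))$ determines $\alpha$. The *depth* of a point $y\in T_\alpha$ is $d_T(y,o_\alpha)$.

The *children* of $gH$ are the cosets contained in $gH\gamma H$. Their number is
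$$\sigma=[H:H\cap\gamma H\gamma^{-1}].$$
We have $\sigma\ge2$. Otherwise the lattice $x(H)$ would be contained in $Rx(H)$. The two would then be equal, having the same covolume, and $R$ would have finite order.

If $\alpha'$ is a child of $\alpha$, then $o_{\alpha'}$ has depth $\ell$ in $T_\alpha$, and $T_{\alpha'}\subset T_\alpha$ is the component of $T\setminus\{o_{\alpha'}\}$ not containing $o_\alpha$.

Let $V_D$ be the set of descendants of $H$ in generation $D$, with $V_0=\{H\}$. For $\alpha\in V_D$ we have $\rho(\alpha)=R^D$ and $d_T(o,o_\alpha)=D\ell$, and the points associated with the ancestors of $\alpha$ lie on $[o,o_\alpha]$. Thus ancestors are unique, $|V_D|=\sigma^D$, and the half-trees $T_\alpha$, $\alpha\in V_D$, are pairwise disjoint.

Let $S_D\subset G$ be the union of the cosets in $V_D$. Then
$$\varphi(x(gh)-x(g))=\zeta^D\qquad(g\in S_D). \tag{2.3}$$

**Lemma 2.1.** *There are maps $\pi\colon S_D\to S_{D-1}$, for $D\ge1$, that send each coset bijectively onto its parent and satisfy $d(g,\pi g)\le C$.*

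*Proof.* By left translation it suffices to treat the finitely many children $gH$ of $H$. The groups $H$ and $gHg^{-1}$ act on $E$ as lattices of equal covolume, with kernels of equal order. So $H_1=H\cap gHg^{-1}$ has the same finite index in both. Hence $H=\bigsqcup_i H_1a_i$ and $gH=\bigsqcup_i H_1b_i$, with the same finite number of terms. The bijection $yb_i\mapsto ya_i$, for $y\in H_1$, moves points by at most $\max_i|b_i^{-1}a_i|$. ∎

## 3. The shape of normal forms

The *track* of a path $g_0,g_1,\dots$ in the Cayley graph is the sequence $g_0o,g_1o,\dots$ in $T$.

Call a strongly connected component of $\mathcal W$ *flat* if it is a single directed cycle whose value fixes a point of $T$. That value has infinite order, by uniqueness of normal forms, and some power of it lies in $H$. So for each state $q$ of a flat component there is a vector $\tau_q\neq0$ such that every path $p$ starting at $q$ and staying in the component satisfies
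$$|\bar p|_T\le C,\qquad \bigl|x(\bar p)-|p|\,\tau_q\bigr|\le C. \tag{3.1}$$

**Lemma 3.1.** *If a path $p$ lies in a component that is not flat, then $|p|\le C(1+|\bar p|_T)$, and its track lies within $C$ of the geodesic $[o,\bar po]$.*

*Proof.* We first show that, for each $r$, the component contains only finitely many paths with $|\bar p|_T\le r$. This is clear if the component has no edges, or is a single cycle with hyperbolic value.

Otherwise some state $q$ has two loops $u_1,u_2$ that begin with different edges. If the assertion fails, then closing up the paths gives infinitely many loops $c$ at $q$ with $|\bar c|_T$ bounded. By Ramsey's theorem, infinitely many of them form either an antichain or a chain for the prefix order.

In the chain case they are prefixes $c_1,c_2,\dots$ of one infinite path, and we may assume $|c_{i+1}|>|c_i|+|u_1|+|u_2|$. Append to each $c_i$ one of $u_1,u_2$ that leaves this infinite path. The resulting loops form an antichain.

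So in either case there is an infinite set of loops at $q$, none a prefix of another, all satisfying $|\bar c|_T\le r'$ for some $r'$. Take $N$ of them. Their $N^i$ concatenations with $i$ factors are distinct paths, so they have distinct values. By (2.2),
$$N^i\le C^{r'i+1}(1+C_Ni)^n\qquad\text{for all }i,$$
where $C_N$ depends on the chosen loops. Hence $N\le C^{r'}$, which is absurd since $N$ is arbitrary. This proves the assertion.

Consequently there is $P$ such that every path in the component with $|\bar p|_T\le2\kappa$ has length at most $P$. Let $y_0,\dots,y_N$ be the track of any path in the component. Join consecutive points by geodesics, and put $I=[y_0,y_N]$.

Let $y$ be the projection of $y_i$ to $I$. The interpolated track passes through $y$ both at or before time $i$ and at or after time $i$. So there are $s\le i\le s'$ with $y_s$ and $y_{s'}$ within $\kappa$ of $y$. Then $s'-s\le P$, and $d_T(y_i,I)\le\kappa(P+1)$.

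This neighbourhood of $I$ contains at most $C(1+|I|)$ points of $Go$, and each is visited at most $P+1$ times. This gives the length bound. ∎

Every path $p$ in $\mathcal W$ decomposes into boundedly many maximal subpaths lying in components, separated by single edges. Call these subpaths its *pieces*. Define
$$\Lambda(p)=1+\sum_{p'\text{ flat piece}}|x(\bar p')|+\sum_{p'\text{ non-flat piece}}|\bar p'|_T,\qquad \Lambda(g)=\Lambda(w_g).$$
This substitute for length behaves well even when the structure is asynchronous.

**Lemma 3.2.**

(a) *$C^{-1}(1+|p|)\le\Lambda(p)\le C(1+|p|)$.*

(b) *$|\Lambda(pp')-\Lambda(p)-\Lambda(p')|\le C$ for consecutive paths $p,p'$.*

(c) *$|\Lambda(g)-\Lambda(g')|\le C\,d(g,g')$.*

*In particular $\Lambda(g)$, $1+|w_g|$ and $1+|g|$ are comparable.*

*Proof.* Parts (a) and (b) follow from (3.1) and Lemma 3.1. For (b), note that cutting a path splits at most one piece.

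For (c) we may assume $d(g,g')=1$. Cut $w_g$ at the ends of its pieces, and cut $w_{g'}$ at corresponding times under (2.1). Let $p$ be a piece of $w_g$ and $p'$ the corresponding subpath of $w_{g'}$.

If $p$ is not flat, then
$$\Lambda(p')\ge|\bar p'|_T-C\ge|\bar p|_T-C.$$
If $p$ is flat, then the track of $p'$ has bounded diameter. The non-flat pieces of $p'$ then have bounded length, so
$$\Lambda(p')\ge|x(\bar p')|-C\ge|x(\bar p)|-C.$$
Summing and using (b) gives $\Lambda(g')\ge\Lambda(g)-C$. The reverse inequality follows by symmetry. ∎

Suppose a subpath of $w_g$ lies in a flat component and starts at the state $q$, after the prefix $u$. Its *direction* is the line $\mathbb R\,\rho(\bar u)\tau_q\subset E$. All subpaths of a flat piece have the same direction.

For a line $\theta$ through the origin, let $\Lambda_\theta(g)$ be the sum of $|x(\bar p)|$ over the flat pieces $p$ of $w_g$ with direction $\theta$. Then
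$$\sum_\theta\Lambda_\theta(g)\le\Lambda(g). \tag{3.2}$$

**Lemma 3.3.** *For each $K$ there is $C_K$ with the following property. Suppose $d(g,z)\le K$. Let $p$ be a flat subpath of $w_g$ with direction $\theta$, whose track starts within $K$ of $o$. Then $|x(\bar p)|\le\Lambda_\theta(z)+C_K$.*

*Proof.* All bounds in this proof depend only on $K$. Let $p'$ be the subpath of $w_z$ corresponding to $p$. Its track stays in a bounded ball about $o$, so its non-flat pieces have bounded length. Also, $\theta$ and the directions of the flat pieces of $p'$ belong to a finite set depending only on $K$.

The image of $p'$ in $E$ stays within bounded distance of a line parallel to $\theta$. By (3.1), its flat pieces with direction other than $\theta$ therefore have bounded length. The remaining pieces are subpaths of distinct flat pieces of $w_z$ with direction $\theta$. So $|x(\bar p')|$, and hence $|x(\bar p)|$, exceeds $\Lambda_\theta(z)$ by at most a bounded amount. ∎

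## 4. Normal forms move little after a late cut

Let $g\in S_D$ and $j\le D$, and let $\alpha_j(g)\in V_j$ be the ancestor of $gH$. The *$j$-th cut* of $w_g$ is the end of the longest prefix $u$ with $\bar uo\notin T_{\alpha_j(g)}$. The empty prefix qualifies, so the cut exists.

The point $\bar uo$ is within $\kappa$ of $o_{\alpha_j(g)}$. The cuts are weakly increasing in $j$, and the $D$-th cut is the end of $w_g$. Put
$$X_j(g)=x(\bar u),\qquad \Psi_j(g)=\varphi\bigl(x(g)-X_j(g)\bigr).$$

**Proposition 4.1.** *For every integer $m\ge0$ and every $\eta>0$, there are a finite nonempty set $J$ of positive integers and a constant $C_*$ such that, for all $z\in H$,*
$$\frac1{|J|}\sum_{j\in J}\ \sum_{D=j}^{j+m}\ \sigma^{-D}\sum_{\substack{g\in S_D\\ \pi^Dg=z}}|\Psi_j(g)|\ \le\ \eta\,\Lambda(z)+C_*. \tag{4.1}$$

The innermost sum has exactly $\sigma^D$ terms.

*Proof.* We first choose an integer $r\ge 1$, and then a set $J\subset[r,\infty)$.

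*Step 1: deep excursions after the cut are rare.* By (3.1) and Lemma 3.1 there are constants $B,C_0$ such that the track of any normal form lies within $C_0$ of a union of at most $B$ geodesics issuing from $o$. Each such geodesic meets at most one $T_\alpha$ with $\alpha\in V_j$. So the track reaches depth greater than $C_0$ in at most $B$ of these half-trees.

Let $r\le j\le D\le j+m$. For $g\in S_D$ put $g'=\pi^{D-j+r}g\in S_{j-r}$. Call $g$ *bad* for $j$ if the track of $w_{g'}$ reaches depth greater than $C_0$ in $T_{\alpha_j(g)}$. Otherwise call it *good*.

Among the $g\in S_D$ with a given $g'$, the coset $\alpha_j(g)$ takes $\sigma^r$ values equally often. Hence the proportion of bad terms in the innermost sum of (4.1) is at most $B\sigma^{-r}$.

By Lemmas 2.1 and 3.2, every term satisfies $|\Psi_j(g)|\le C|w_g|\le C(\Lambda(z)+D)$. So the bad terms contribute at most
$$C(m+1)\sigma^{-r}\Lambda(z)$$
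to the left side of (4.1), plus a constant independent of $z$. Fix $r$ so that the coefficient of $\Lambda(z)$ is at most $\eta/2$.

*Step 2: good terms use few directions.* Let $g$ be good. The words $w_g$ and $w_{g'}$ fellow travel with constant $C(m+r)$. So, from the $j$-th cut onwards, the track of $w_g$ stays within $r'$ of $o_{\alpha_j(g)}$, where $r'$ depends on $m$ and $r$ but not on $j$.

The non-flat pieces of this suffix have length at most $C(1+r')$. At every vertex of the suffix, $\rho$ takes a value in $R^j\Sigma$, where $\Sigma=\rho(\{f:|f|_T\le r'\})$ is finite. So the flat pieces of the suffix have directions in $R^j\Theta_0$, for a finite set of lines $\Theta_0$ that does not depend on $j$.

Let $\Theta$ consist of the lines in $\Theta_0$ that are not contained in $\ker\varphi$. Since $\ker\varphi$ is $R$-invariant, (3.1) shows that flat pieces with direction outside $R^j\Theta$ contribute a bounded amount to $\Psi_j(g)$. Apply Lemma 3.3 to the other flat pieces, with $z=\pi^Dg$. This gives
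$$|\Psi_j(g)|\le C\sum_{\theta\in R^j\Theta}\Lambda_\theta(z)+C_{j,m,r}. \tag{4.2}$$
The first constant here is independent of $j$, $m$ and $r$.

*Step 3: different levels use different directions.* For $\theta\in\Theta$, the image $\varphi(R^i\theta)=\zeta^i\varphi(\theta)$ is a real line in $\mathbb C$. No nonzero power of $\zeta$ is real. So for $\theta,\theta'\in\Theta$, the equation $R^i\theta=\theta'$ has at most one integer solution $i$.

There are therefore arbitrarily large finite sets $J\subset[r,\infty)$ for which the sets $R^j\Theta$, $j\in J$, are pairwise disjoint. For such $J$, (4.2) and (3.2) show that the good terms contribute at most
$$\frac{C(m+1)}{|J|}\Lambda(z)$$
to the left side of (4.1), plus a constant independent of $z$. Choose $J$ so that this coefficient is at most $\eta/2$. ∎

## 5. A linear recurrence

Let $\mathcal M$ be the product of $\mathcal M_h$ with a copy of $\mathcal W$ reading the first tape. Its runs still correspond bijectively to the elements of $G$. Each path $\beta$ in $\mathcal M$ projects to a path in $\mathcal W$. We write $\bar\beta$ and $\Lambda(\beta)$ for the value and the $\Lambda$-length of this projection.

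For $g\in S_D$ and $i\le D$, cut the run of $g$ at the last vertex at which the track of the first tape is outside $T_{\alpha_i(g)}$. At that vertex the first tape has read $w_g$ exactly up to its $i$-th cut.

A *type* is a pair $(q,\alpha)$, where $q$ is a state of $\mathcal M$ and $\alpha\in G/H$ satisfies $d_T(o,o_\alpha)\le\kappa$ and $o\notin T_\alpha$. There are finitely many types, say $k$. We use the following terms.

- An *$i$-head of type $(q,\alpha)$* is a path $\beta$ from an initial state to $q$ with $\bar\beta\alpha\in V_i$.
- A *block from $(q,\alpha)$ to $(q',\alpha')$* is a path $\beta$ from $q$ to $q'$, possibly of length zero, such that $\bar\beta\alpha'$ is a child of $\alpha$, and $\bar\beta'o\in T_\alpha$ for every initial subpath $\beta'$ of positive length.
- A type is *final* if it equals $(q,H)$ with $q$ a final state.

**Lemma 5.1.** *Let $D\ge i$. Cutting runs at levels $i,\dots,D$ gives a bijection from $S_D$ to the set of sequences $(\beta_i,\omega_i,\dots,\beta_D,\omega_D)$ in which $\beta_i$ is an $i$-head of type $\omega_i$, each later $\beta_l$ is a block from $\omega_{l-1}$ to $\omega_l$, and $\omega_D$ is final.*

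*Proof.* Given $g\in S_D$, let $q_l$ be the state and $f_l\in G$ the value of the first tape at the $l$-th cut. Put $\omega_l=(q_l,f_l^{-1}\alpha_l(g))$. The required conditions follow from the definition of the cuts. The $D$-th cut is the end of the run, so $\omega_D$ is final.

Conversely, take such a sequence, with $\omega_l=(q_l,\alpha'_l)$, and put $f_l=\bar\beta_i\cdots\bar\beta_l$. The concatenation of the paths is the run of $g=f_D$. The cosets $f_l\alpha'_l$ form a line of descent that starts in $V_i$ and ends at $gH$. So $g\in S_D$ and $f_l\alpha'_l=\alpha_l(g)$.

By the definition of a type, $f_lo\notin T_{\alpha_l(g)}$. At all later vertices of the run the track lies in $T_{\alpha_l(g)}$, by the block condition and the nesting of the half-trees. So the division points are exactly the cuts. ∎

Fix an integer $c\ge1$ such that, along every run, the tracks of the two tapes are within $c\ell$ of each other. For $g\in S_D$ with $D\ge j+c$, define
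$$\Delta_j(g)=\varphi\bigl(X_j(gh)-X_j(g)\bigr).$$
By (2.3),
$$\Delta_j(g)=\zeta^D+\Psi_j(g)-\Psi_j(gh). \tag{5.1}$$

**Lemma 5.2.** *$\Delta_j(g)$ depends only on the $(j+c)$-head of the run of $g$ and its type. It does not depend on $D$ or on the later blocks.*

*Proof.* The head and its type determine $\alpha_{j+c}(g)$, and hence determine $\alpha_j(g)=\alpha_j(gh)$. After the head, the track of the first tape lies in $T_{\alpha_{j+c}(g)}$, so it has depth greater than $c\ell$ in $T_{\alpha_j(g)}$. The track of the second tape therefore also lies in $T_{\alpha_j(g)}$. So the $j$-th cuts of both $w_g$ and $w_{gh}$ occur within the head and can be read from it. ∎

Fix $j$ and $\varepsilon>0$. For $g\in S_D$ with $D\ge j+c$, use Lemma 5.1 with $i=j+c$ to define
$$W(g)=\exp\Bigl(-\varepsilon\sum_{l=j+c}^{D}\Lambda(\beta_l)\Bigr),\qquad y_D=\sigma^{-D}\sum_{g\in S_D}W(g)\Delta_j(g).$$

**Lemma 5.3.** *These sums converge absolutely. There is a nonnegative $k\times k$ matrix of spectral radius at most $1$ whose characteristic polynomial $\chi(X)=\sum_{i=0}^k\chi_iX^i$ satisfies*
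$$\sum_{i=0}^k\chi_i\,y_{j+c+i}=0. \tag{5.2}$$

*Proof.* By Lemma 3.2(a), $\sum_l\Lambda(\beta_l)\ge C^{-1}|w_g|$. Also $|w_g|\ge C^{-1}|x(g)|$. The map $x$ sends each coset of $H$, with bounded multiplicity, onto an isometric copy of the lattice $x(H)$. Therefore
$$\sum_{g\in S_D}W(g)(1+|w_g|)\le C_\varepsilon\,\sigma^D\qquad\text{for all }D\ge j+c. \tag{5.3}$$
Since $|\Delta_j(g)|\le C(1+|w_g|)$, this gives absolute convergence.

Call a type *used* if it occurs in some sequence of Lemma 5.1 with $i=j+c$. For used types $\omega,\omega'$ put
$$M_{\omega\omega'}=\sigma^{-1}\sum_{\beta\text{ block from }\omega\text{ to }\omega'}e^{-\varepsilon\Lambda(\beta)}.$$
Set all other entries of $M$ to zero.

For used $\omega$ and $\omega'$, fix an initial part of a sequence ending at $\omega$ and a terminal part starting at $\omega'$. Any chain of $N$ blocks from $\omega$ to $\omega'$ can be inserted between them. So (5.3) shows that $(M^N)_{\omega\omega'}$ is finite and bounded in $N$. Thus $M$ has finite entries and spectral radius at most $1$.

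For a used type $\omega$, let $a_\omega$ be the sum of $\sigma^{-j-c}e^{-\varepsilon\Lambda(\beta)}\Delta_j$ over the $(j+c)$-heads $\beta$ of type $\omega$. This is well defined by Lemma 5.2 and converges by (5.3). Put $a_\omega=0$ for unused types, and let $b$ be the indicator vector of the final types. Lemma 5.1 gives
$$y_D=a^{\mathsf T}M^{D-j-c}\,b.$$
Now apply the Cayley–Hamilton theorem. ∎

The matrix $M$ depends on $j$ and $\varepsilon$, but its size does not. The next bound is therefore uniform in both.

**Lemma 5.4.** *There is $\mu>0$, depending only on $k$ and $\zeta$, such that $|\det(\zeta I-M)|\ge\mu$ for every nonnegative $k\times k$ matrix $M$ of spectral radius at most $1$.*

*Proof.* The nonnegative matrices with all row sums at most $1$ form a compact set. By the Perron–Frobenius theorem, applied to irreducible diagonal blocks, their eigenvalues of modulus $1$ are roots of unity. So $|\det(\zeta I-\cdot)|$ has a positive minimum $\mu$ on this set.

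Given $M$ and $0<s<1$, the positive vector $v=\sum_{i\ge0}(sM)^i\mathbf 1$ satisfies $sMv\le v$. Conjugating $sM$ by the diagonal matrix with diagonal $v$ puts it in the compact set. Hence $|\det(\zeta I-sM)|\ge\mu$. Let $s\to1$. ∎

## 6. Proof of Theorem A

**(2) ⇒ (3).** Keep the assumptions of §§2–5 and put $m=c+k$. Let $\eta>0$, and take $J$ and $C_*$ from Proposition 4.1. Below, $o(1)$ refers to $\varepsilon\to0$ with $\eta$ and $J$ fixed. The constants $C$ do not depend on $\eta$, $J$ or $\varepsilon$.

For $0<\varepsilon\le1$ put $Z=\sum_{z\in H}e^{-\varepsilon\Lambda(z)}$. On $H$, the function $\Lambda(z)$ is comparable to $1+|x(z)|$. Counting lattice points gives $Z\ge C^{-1}\varepsilon^{-n}$ and
$$\sum_{z\in H}\Lambda(z)e^{-\varepsilon\Lambda(z)}\le C\varepsilon^{-n-1}\le CZ/\varepsilon. \tag{6.1}$$

Let $j\in J$, $j+c\le D\le j+m$ and $g\in S_D$. The exponent defining $W(g)$ has at most $k+1$ terms. So Lemma 3.2(b) gives $|\log W(g)+\varepsilon\Lambda(g)|\le C\varepsilon$. By Lemmas 3.2(c) and 2.1 we obtain, uniformly in $g$,
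$$|W(g)-W(gh^{-1})|\le C\varepsilon\,W(g), \tag{6.2}$$
$$W(g)=(1+o(1))\,e^{-\varepsilon\Lambda(\pi^Dg)}. \tag{6.3}$$
Since $\pi^D\colon S_D\to H$ is $\sigma^D$-to-one, (6.3) gives
$$\sigma^{-D}\sum_{g\in S_D}W(g)=(1+o(1))Z. \tag{6.4}$$

Multiply (4.1) by $e^{-\varepsilon\Lambda(z)}$ and sum over $z\in H$. By (6.1) and (6.3), for every sufficiently small $\varepsilon$ there is $j\in J$ such that
$$\sigma^{-D}\sum_{g\in S_D}W(g)|\Psi_j(g)|\le 2\Bigl(\frac{C\eta}{\varepsilon}+C_*\Bigr)Z\qquad(j+c\le D\le j+m). \tag{6.5}$$
Use this $j$.

The set $S_D$ is invariant under right multiplication by $h$. So (5.1) and a change of variable give
$$y_D=\zeta^D\sigma^{-D}\sum_{g\in S_D}W(g)+\sigma^{-D}\sum_{g\in S_D}\bigl(W(g)-W(gh^{-1})\bigr)\Psi_j(g).$$
By (6.2), (6.4) and (6.5),
$$\bigl|y_D/Z-\zeta^D\bigr|\le C\eta+o(1)\qquad(j+c\le D\le j+c+k).$$

Substitute this in (5.2). The roots of the monic polynomial $\chi$ lie in the closed unit disc, so $\sum_i|\chi_i|\le2^k$. With Lemma 5.4 we get
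$$\mu\le|\chi(\zeta)|\le2^k\bigl(C\eta+o(1)\bigr).$$
Choose $\eta$ with $2^kC\eta<\mu/2$, and then choose $\varepsilon$ small. This is a contradiction.

**(3) ⇒ (4).** The subgroup $G_0=\ker\rho$ has finite index, so it is finitely generated. Choose $N\cong\mathbb Z^n$ of finite index in a vertex stabiliser of $G_0$. It acts faithfully on $E$ by translations.

If $g\in G_0$ and $z\in N\cap g^{-1}Ng$, then $z$ and $gzg^{-1}$ are elements of $N$ with the same translation vector, so they are equal. Intersecting over a finite generating set gives a finite-index subgroup $N_1\le N$ that is central in $G_0$.

The finitely generated group $G_0/N_1$ acts with finite stabilisers on the subtree fixed by $N_1$, so it is virtually free. The preimage of a free subgroup $F$ of finite index is isomorphic to $N_1\times F$.

**(4) ⇒ (1) ⇒ (2).** Free groups and free abelian groups of finite rank are automatic. Automaticity passes to direct products and to finite-index overgroups [E+, §4.1]. Automatic groups are asynchronously automatic. ∎

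## 7. Proof of Theorem C

Let $G$ be as in Theorem C, with Bass–Serre tree $T$ and modular homomorphism $\rho$. Constants now depend only on this graph of groups and the choices made below. We use three facts from [SV, Theorem 1.1, §2.3 and §4].

- $G$ acts affinely on $\mathbb R^n$ with linear part $\rho$, and the vertex groups act faithfully as lattices of translations.
- If $\rho(G)$ is bounded, and so preserves an inner product, then the action on $\mathbb R^n\times T$ is isometric, proper and cocompact.
- $G$ is biautomatic if and only if $\rho(G)$ is finite.

Automatic groups satisfy a quadratic isoperimetric inequality [E+, §2.3]. So Theorem C follows from Theorem A and the next proposition. Its proof is a version of the corridor method of [BG].

**Proposition 7.1.** *If $G$ satisfies a quadratic isoperimetric inequality, then $\rho(G)$ is bounded.*

*Proof.* Vertex stabilisers lie in $\ker\rho$. So we can choose Euclidean norms $\|\cdot\|_v$ on $\mathbb R^n$, indexed by the vertices of $T$, with $\|\rho(g)y\|_{gv}=\|y\|_v$. Norms at adjacent vertices are uniformly comparable. For an edge $e$, let $\|\cdot\|_e$ be the maximum of the norms at its ends.

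Let $Y$ be the graph with vertex set $\mathbb R^n\times\mathrm{Vert}(T)$ and two kinds of edge:

- *horizontal* edges from $(y,v)$ to $(y,v')$, when $v$ and $v'$ are adjacent;
- edges from $(y,v)$ to $(y',v)$, when $\|y-y'\|_v\le1$.

The action of $G$ on $Y$ is cobounded and metrically proper, so $Y$ is quasi-isometric to $G$. Hence every loop $\lambda$ in $Y$ is, as a 1-cycle, a sum of at most $C|\lambda|^2$ loops of length at most $C$.

For an oriented edge $e$ of $T$, let $\Phi_e(\lambda)$ be the signed sum of the coordinates $y$ at which $\lambda$ crosses $e$. This is additive in $\lambda$. A loop crosses $e$ equally often in both directions, so $\Phi_e(\lambda)$ is a sum of differences of such coordinates. It follows that $\sum_e\|\Phi_e(\lambda)\|_e$ is bounded on loops of bounded length. Therefore
$$\sum_e\|\Phi_e(\lambda)\|_e\le C|\lambda|^2 .$$

Take vertices $o,u_0,\dots,u_s$ and vectors $y_0,\dots,y_s$ with sum zero. Form a loop as follows. For each $i$ in turn, travel horizontally from $o$ to $u_i$, move by $y_i$ in the fibre over $u_i$, and return horizontally to $o$. Let $\mathcal E$ be the set of edges of $[o,u_0]$ that lie on no other $[o,u_i]$. For $e\in\mathcal E$ we have $\Phi_e=\pm y_0$. Thus
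$$\sum_{e\in\mathcal E}\|y_0\|_e\le C\Bigl(\sum_{i=0}^s\bigl(1+d_T(o,u_i)+\|y_i\|_{u_i}\bigr)\Bigr)^2. \tag{7.1}$$

We now go through the standard types of action on a tree. If $G$ fixes a vertex, then $\rho$ is trivial. Assume it does not.

*Case 1: $G$ preserves a line.* A subgroup of index at most two is $\mathbb Z^n\rtimes_Q\mathbb Z$ for some $Q\in GL_n(\mathbb Z)$. By [BG], its Dehn function is at least cubic unless $Q$ has finite order. So $\rho(G)$ is finite.

*Case 2: $G$ fixes an end and preserves no line.* Then $G=\langle\mathbb Z^n,t\mid tzt^{-1}=Qz\rangle$ for an integer matrix $Q$ with $|\det Q|\ge2$. Use the tree of this splitting, with $o$ the vertex stabilised by $\mathbb Z^n$, and choose $z\in\mathbb Z^n\setminus Q\mathbb Z^n$.

Apply (7.1) with $u_0=t^io$, $u_1=zt^io$ and $y_0=-y_1=Q^iy$, where $\|y\|_o=1$. The two geodesics share no edge, so $\|Q^iy\|_o\le Ci^2$ for all $i\ge1$. This contradicts $|\det Q|\ge2$.

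*Case 3: $G$ contains two hyperbolic elements with disjoint axes.* Fix such a pair, and let $o$ belong to a finite set of representatives for the orbits of vertices. Let $u$ be any vertex, and put $N=1+d_T(o,u)$.

For one of the two elements, say $f$, the projection of $u$ to the axis of $f$ is an endpoint of the bridge between the two axes. For $i\ge1$, the geodesic $[u,f^iu]$ passes through this endpoint. So $[o,u]\cap[o,f^iu]$ has length at most $C$.

Let $\sum_{i=0}^nc_iX^i$ be the characteristic polynomial of $\rho(f)$, and note that $c_0\ne0$. For $\|y\|_u=N$, apply (7.1) with $u_i=f^iu$ and $y_i=c_i\rho(f)^iy$. These vectors sum to zero by the Cayley–Hamilton theorem. The right side of (7.1) is at most $CN^2$, and $\mathcal E$ omits only boundedly many edges of $[o,u]$.

By comparability of adjacent norms, homogeneity and equivariance, we obtain for all vertices $u,u'$ and all $y$:
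$$\sum_{v\in[u,u']}\|y\|_v\le C\,(1+d_T(u,u'))\,\|y\|_u.$$
Put $\nu(u,v)=\sup_{y\ne0}\|y\|_v/\|y\|_u$. Summing over an orthonormal basis for $\|\cdot\|_u$ gives
$$\sum_{v\in[u,u']}\nu(u,v)\le C\,(1+d_T(u,u')). \tag{7.2}$$

Along the axis of a hyperbolic element $g$, (7.2) shows that $\|\rho(g)^{\pm i}\|$ grows at most linearly in $i$. So $|\det\rho(g)|=1$. Elliptic elements lie in $\ker\rho$, so this holds for all $g\in G$. The volume forms of all the norms are therefore uniformly comparable, and comparing singular values gives
$$\nu(v,u')\le C\,\nu(u',v)^{n-1}.$$

Finally, apply (7.2) from both ends of $[u,u']$. Some vertex $v$ of this geodesic satisfies $\nu(u,v)+\nu(u',v)\le C$. Then $\nu(u,u')\le\nu(u,v)\nu(v,u')\le C$. Taking $u'=g^{-1}u$ bounds the operator norm of $\rho(g)$ independently of $g$. ∎
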